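# When Does Demand Identify Social Welfare?

Claude

*Autonomous unpublished manuscript*

**Abstract.** When discrete alternatives are priced separately, social welfare can be computed from choice probabilities under unrestricted preference heterogeneity. With linear prices, particular welfare measures are known to be unidentified, which leaves open whether a better-chosen measure is identified. We settle this for every compact menu of bundles. Some normalization of utilities makes average welfare identified if and only if one alternative can be priced separately from all others, or the menu consists of three ordered quantities. For the latter case we give a closed-form formula. On every other menu all normalizations fail, even when income effects are arbitrarily small. With divisible goods, demand does not even reveal Pareto improvements: populations with identical demand at all budgets can unanimously rank the same policies in any order. With two goods, such a reversal for a group of positive mass is compatible with every regular demand distribution.

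JEL Codes: C14, D11, D12, D61, D63

## 1 Introduction

A planner who evaluates a tax or subsidy by the Bergson–Samuelson criterion needs the population average of suitably scaled indirect utilities. The data, at best, give the distribution of choices at each price and income. They do not show what the same person would choose at two different budgets. The question is whether the first object can be recovered from the second without restricting unobserved heterogeneity.

For multinomial choice the answer is yes. Bhattacharya and Komarova 2022 measure utility in money at the outside option, and express its distribution through choice probabilities. Related formulae appear in Bhattacharya 2015, 2018 and Capéau et al 2023. For goods sold at a constant unit price, the known results are negative, but each concerns a particular measure. Hicksian variations are not identified for ordered choice (Bhattacharya 2015), and average equivalent variation is not identified for continuous choice (Hausman and Newey 2016). The formula of Bhattacharya and Komarova requires unobservable prices in both cases (their Section 2.6). Research has therefore turned to bounds (Hausman and Newey 2016, Cosaert and Demuynck 2018, Deb et al 2023), approximations (Gauthier et al 2023), and restricted preferences (Sandomirskiy and Ushchev 2024). But the planner may scale each person's utility in infinitely many ways, and the failure of one scaling says little about the others.

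The present paper determines exactly when some scaling works. Theorem 1 shows that there are two cases. One is the separately priced alternative used by Bhattacharya and Komarova. The other is choice among three ordered quantities, the example with which they illustrate the limits of their formula. On any other menu, no scaling identifies even the ranking of policies by average welfare. This includes four ordered quantities, two indivisible goods with additive prices, and divisible goods. The impossibility holds although demand is known at all budgets, the policies lie in an arbitrarily small open set, and preferences are arbitrarily close to quasilinear.

For divisible goods we go further and dispense with interpersonal comparisons. Theorem 2 constructs observationally equivalent populations of smooth consumers who unanimously rank given policies in any prescribed order. Hence no criterion that respects the Pareto principle is identified, whether additive or not. Theorem 3 starts instead from a given two-good demand distribution. It shows that every consumer can be made to share, up to an explicit tolerance, the welfare ranking implied by any demand curve within the support.

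It is known that a representative consumer may oppose the unanimous preference of the actual consumers, cf. Dow and Werlang 1988, Kirman 1992 and Jerison 2006. Those examples match mean demand, whereas ours match its entire distribution. Our proofs borrow the representation of random utility by flows (Fiorini 2004), the exchange of upper and lower parts of two rankings (cf. Fishburn 1998, Turansick 2022), and quantile demand (Dette et al 2016, Hausman and Newey 2016).

Section 2 states and proves the results, Section 3 gives an illustration, and Section 4 concludes. Two technical steps are in the appendix.

## 2 Theory

### 2.1 Set-up and Main Result

Consumers choose from a compact menu $X\subset\mathbb R^d$, $d\ge1$, whose affine hull is $\mathbb R^d$. At the budget $z=(p,y)\in\mathbb R^d\times\mathbb R$, choosing $x$ leaves $y-p\cdot x$ units of numeraire. Consumer $\eta$ has a utility $U(x,n,\eta)$ that is continuous in $(x,n)$ and, for each $x$, strictly increasing in the numeraire $n$ with range $\mathbb R$.

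We identify consumers who have the same preferences. Each is represented by the utility that equals $n$ at a fixed point of $X$, with the topology of locally uniform convergence. A *population* $\mu$ is a probability distribution over consumers with compact support. Compactness serves only to make averages finite. Two populations are *equivalent* if the set of optimal choices has the same distribution in both at every budget.

**Normalization**: A normalization assigns to each consumer a continuous, strictly increasing function $v_\eta$. Individual welfare and average social welfare (ASW) are then

$$W(z,\eta)=v_\eta\Big(\max_{x\in X}U(x,y-p\cdot x,\eta)\Big),\qquad \mathcal W(z,\mu)=\int W(z,\eta)\,d\mu(\eta).\tag{1}$$

We require only that $W$ be measurable, and bounded on compact sets. The dependence of $v_\eta$ on $\eta$ is otherwise arbitrary. Thus (1) covers all money metrics, all preference-dependent welfare weights, and all degrees of inequality aversion.

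**Income Effects**: A consumer has income effects *below* $\varepsilon$ if $(x,n)\sim(x',n')$ and $(x,n+t)\sim(x',n'+t')$, with $t>0$, imply $t'<(1+\varepsilon)t$. Quasilinearity is the case $t'=t$.

**Freely Priced Alternatives**: A point $x_0\in X$ is *freely priced* if it lies outside the affine hull of $X\setminus\{x_0\}$. Equivalently, the numeraire left after choosing $x_0$ can be varied while that left after every other choice stays fixed. In multinomial choice, $X$ is the vertex set of a simplex and every alternative is freely priced. Under a two-part tariff, $X=\{(0,0)\}\cup(\{1\}\times[0,1])$ and non-participation is freely priced. No point of $\{0,1,2\}$, $\{0,1\}^2$ or $[0,1]^d$ is freely priced.

**Theorem 1.** *Let $B$ be a nonempty open set of budgets and let $\varepsilon>0$. The following are equivalent.*

*(a) Either some alternative is freely priced, or $d=1$ and $X$ has exactly three points.*

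*(b) Under some normalization, equivalent populations have the same distribution of $W(z,\eta)$ at every budget $z$.*

*(c) Under some normalization, equivalent populations whose members have income effects below $\varepsilon$ have the same ASW ranking of the budgets in $B$.*

The idea of the necessity proof is as follows. If ASW is identified, then the utility gained between two nearby indifference sets cannot depend on the rest of a consumer's preferences. These gains define a field $\alpha$ of marginal utilities. Changes in the population that are invisible at linear prices impose differential equations on $\alpha$. Unless (a) holds, these equations force $\alpha$ to vanish on an open set.

**Proof.** We first fix notation for a finite menu $\{x_j:j\in\mathcal J\}$. Identify a budget with the vector $\ell=(y-p\cdot x_j)_{j\in\mathcal J}$. Budgets form a subspace $L\subset\mathbb R^{\mathcal J}$ of dimension $d+1$, which contains $\mathbf 1=(1,\dots,1)$. Choice is defined at every $\ell\in\mathbb R^{\mathcal J}$ but observed only on $L$. Let $q_j(\ell)$ be the probability that $j$ is the unique optimum.

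Writing $U_j=U(x_j,\cdot)$, we describe a consumer by her *indifference path*

$$\Gamma=\{(U_j^{-1}(u))_{j\in\mathcal J}:u\in\mathbb R\}.$$

This curve increases strictly in every coordinate. Let $b(\ell,\Gamma)$ be its least point satisfying $b\ge\ell$. The optimal alternatives are those with $b_j=\ell_j$. A normalization amounts to a continuous, strictly increasing function $v_\Gamma$ on each path, with $W(\ell,\Gamma)=v_\Gamma(b(\ell,\Gamma))$.

**(a) implies (b).** For a freely priced $x_0$, the argument is that of Bhattacharya and Komarova. Let $W$ be the amount of numeraire which, together with $x_0$, yields the attained utility. Then $W\ge y-p\cdot x_0$. For $c\ge y-p\cdot x_0$, we have $W\le c$ exactly when $x_0$ is optimal at the budget that leaves $c$ at $x_0$ and agrees with $z$ elsewhere.

Now let $x_0<x_1<x_2$, with $x_1=\theta x_0+(1-\theta)x_2$, and take

$$v_\Gamma(a)=\min\{a_1,\ \theta a_0+(1-\theta)a_2\}.$$

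Then $W(\ell,\Gamma)\ge\ell_1$. Fix $c\ge\ell_1$, and let $a\in\Gamma$ satisfy $v_\Gamma(a)=c$. We have $W>c$ exactly when $a_0<\ell_0$ or $a_2<\ell_2$. These events are disjoint, since $\theta a_0+(1-\theta)a_2\ge\ell_1$.

Let $\ell'\in L$ have $\ell'_0=\ell_0$ and $\ell'_1=c$. If $a_0<\ell_0$, then $a_1\ge\ell'_1$ and $a_2>\ell'_2$, so $0$ is the unique optimum at $\ell'$. If $a_0\ge\ell_0$, then $a_1=\ell'_1$ or $a_2\le\ell'_2$, so it is not. Define $\ell''\in L$ symmetrically by $\ell''_2=\ell_2$ and $\ell''_1=c$. It follows that

$$\Pr[W>c]=q_0(\ell')+q_2(\ell'').\tag{2}$$

**(b) implies (c)** is immediate.

**(c) implies (a).** Suppose (c) holds and (a) fails. We treat finite menus here. Section 5.2 reduces the general case to this one.

Given $z^0\in B$ and $t>0$, the utility $U(x,(n-y^0+p^0\cdot x)/t)$ generates at $z^0+tz$ the choice that $U$ generates at $z$. This correspondence preserves equivalence and the bound on income effects. We may therefore take $B$ to be a ball around the origin, of any radius. The budgets at which we compare welfare will lie in a bounded set depending only on the menu and $\varepsilon$, and we let $B$ contain that set.

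Call a path *admissible* if its income effects are below $\varepsilon$. This means that its upward chords lie in the open convex cone

$$K=\{r:0<r_i<(1+\varepsilon)r_j\text{ for all }i,j\}.$$

All paths below are admissible. Joining the lower part of one such path to the upper part of another, at a common point, gives an admissible path.

*Step 1: Welfare differences are identified.* Let $\mu,\mu'$ be equivalent. We claim that $\mathcal W(\cdot,\mu)-\mathcal W(\cdot,\mu')$ is constant on $B$.

Say that $\ell,\ell'\in B$ *cross* if $\ell-\ell'$ has both a positive and a negative coordinate. Some quasilinear consumer then strictly prefers $\ell$, and another strictly prefers $\ell'$. Suppose $\mathcal W(\ell,\cdot)-\mathcal W(\ell',\cdot)$ differed between $\mu$ and $\mu'$. Adding a suitable mass of one of these consumers to both populations would give the two differences opposite signs, contrary to (c). Any two sufficiently close budgets in $B$ cross a common third one, so the claim follows.

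*Step 2: Utility increments are local.*

**Lemma 1.** *Fix a cube in $\mathbb R^{\mathcal J}$, and let $B$ be large enough in terms of it. If two paths $\Gamma,\Gamma'$ share an arc inside the cube, then $v_\Gamma-v_{\Gamma'}$ is constant on that arc.*

Compare both paths with the path that follows $\Gamma$ up to the top of the arc and $\Gamma'$ thereafter. This reduces the lemma to paths that share an entire half $H$, lying above or below some point $b$. It suffices to prove local constancy at each point $c\ne b$ of $H$ in the cube.

Let $\ell^c$ be a vertex of $\{\ell\in L:\ell\le c\}$. It equals $c$ in at least two coordinates $j,k$, and it ranges over a bounded set. Put $g(\ell)=W(\ell,\Gamma)-W(\ell,\Gamma')$.

Take budgets $\ell,\ell'$ near $\ell^c$ with $\ell_j=\ell'_j$. Define $c'_j=\ell_j$, and $c'_i=\max\{c_i,\ell_i,\ell'_i\}$ for $i\ne j$. The point $c'$ is near $c$. So replacing $H$ by the half-line from $b$ through $c'$ gives admissible paths $\tilde\Gamma,\tilde\Gamma'$. Both are indifferent between $\ell$ and $\ell'$.

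The equal mixture of $\Gamma,\tilde\Gamma'$ and the equal mixture of $\Gamma',\tilde\Gamma$ contain the same lower halves and the same upper halves. Choice at a vector $\ell$ depends only on the lower half if $\ell\le b$, and only on the upper half otherwise. The two mixtures are therefore equivalent, and Step 1 gives $g(\ell)=g(\ell')$.

The same holds with $k$ in place of $j$. Since $\ell_j$ and $\ell_k$ vary independently on $L$, the function $g$ is constant near $\ell^c$. Evaluating it at $\ell^c+t\mathbf 1$ for small $t$ proves the lemma.

*Step 3: A field of marginal utilities.* Call a set of $d+1$ affinely independent alternatives a *basis*. Let $C=(-2,2)^{\mathcal J}$, and let $B_0$ be the bounded set of budgets with $|\ell_j|\le2$ on some basis. Write $\partial_j=\partial/\partial a_j$ and $\partial_T=\prod_{j\in T}\partial_j$. Let $e_j$ be the $j$th unit vector. The following consequence of Lemma 1 is proved in Section 5.1.

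**Lemma 2.** *There are signed Radon measures $\alpha_j$, $j\in\mathcal J$, on $\mathbb R^{\mathcal J}$, which do not all vanish on any nonempty open set, with the following property. For $\varphi\in C_c^\infty(C)$ and $i\ne j$, put $Z=(\partial_j\varphi)e_i-(\partial_i\varphi)e_j$. Then there are $\gamma>0$ and admissible populations $\mu,\mu'$, with ties of probability zero at every $\ell\in\mathbb R^{\mathcal J}$, such that*

$$q_h(\ell;\mu)-q_h(\ell;\mu')=\gamma\int_{a_h=\ell_h,\ a\ge\ell}Z_h\,da_{-h}\qquad(h\in\mathcal J,\ \ell\in\mathbb R^{\mathcal J}),\tag{3}$$

$$\mathcal W(\ell,\mu)-\mathcal W(\ell,\mu')=\text{const}-\gamma\int_{a\ge\ell}Z\cdot d\alpha\qquad(\ell\in B_0).\tag{4}$$

*Step 4: Differential equations for $\alpha$.* Fix a basis $\sigma$. If $d=1$, the menu has at least four points, and we let $\sigma$ be the middle two of some four. For $k\notin\sigma$, let $w^k$ be the vector orthogonal to $L$, supported on $\sigma\cup\{k\}$, with $w^k_k=1$. Thus $w^k\cdot a$ is the excess of $a_k$ over the $k$th coordinate of the budget that agrees with $a$ on $\sigma$.

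**Lemma 3.** *Let $k\notin\sigma$, $S=\sigma\cup\{k\}$ and $w=w^k$. Let $a^0\in C$, and let $F\subset S$ be affinely independent. Suppose some budget in the interior of $B_0$ equals $a^0$ on $F$ and is strictly below $a^0$ elsewhere. Then near $a^0$, in the sense of distributions,*

$$(w\cdot a)\,\partial_{S\setminus(G\cup\{i\})}\alpha_i=0\qquad\text{for all }i\in S\text{ and all nonempty }G\subset F\setminus\{i\}.\tag{5}$$

To prove this, choose a small open box $O\subset C$ around $a^0$, with projection $O_F$ on the coordinates in $F$. For each $t\in O_F$ there is then a budget $\ell(t)\in B_0$ that equals $t$ on $F$ and lies below all of $O$ in the other coordinates.

Take $\chi\in C_c^\infty(O)$ and distinct $i,j\in S$. Apply Lemma 2 with $\psi=(w\cdot a)\chi$ and $\varphi=\partial_{S\setminus\{i,j\}}\psi$. Then $Z_i=\partial_{S\setminus\{i\}}\psi$ and $Z_j=-\partial_{S\setminus\{j\}}\psi$. Integrating out the derivatives, we see that the right side of (3) is either zero or

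$$\pm\gamma\int_{a_{-S}\ge\ell_{-S}}\psi(\ell_S,a_{-S})\,da_{-S}.\tag{6}$$

This vanishes on $L$, because $w$ is supported on $S$ and $w\cdot\ell=0$. So $\mu$ and $\mu'$ are equivalent.

By Step 1, the integral in (4) is constant on $B_0$. It is zero at $\ell=2\cdot\mathbf 1$, and hence throughout $B_0$. Taking $\ell=\ell(t)$ shows that the measure $Z\cdot\alpha$ gives zero mass to $\{a_F\ge t\}$ for every $t\in O_F$. Its marginal on the coordinates in $F$ therefore vanishes. In particular, $\int\exp(\xi\cdot a)\,Z\cdot d\alpha=0$ for every $\xi$ supported on $F$.

Integrate by parts. As $\chi$, $i$ and $j$ are arbitrary, the distribution

$$T_i(\xi)=(w\cdot a)\prod_{h\in S\setminus\{i\}}(\partial_h+\xi_h)\,\alpha_i$$

is the same on $O$ for all $i\in S$. It is a polynomial in $(\xi_h)_{h\in F}$. For each $h\in F$, the expression $T_h(\xi)$ does not involve $\xi_h$. The common polynomial is therefore constant. Its coefficient on $\prod_{h\in G}\xi_h$ is the left side of (5), which proves the lemma.

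*Step 5: The contradiction.* Let $\Omega=\{a\in C:w^k\cdot a>0\text{ for all }k\notin\sigma\}$. Lemma 3 applies at each point of $\Omega$ with $F=\sigma$. Use (5) with index $k$ and $G=\sigma$, and then with index $i\in\sigma$ and $G=\sigma\setminus\{i\}$. This gives

$$\alpha_k=0\quad\text{and}\quad\partial_k\alpha_i=0\quad\text{on }\Omega\qquad(k\notin\sigma,\ i\in\sigma).\tag{7}$$

Let $a^*\in\Omega$ equal $0$ on $\sigma$ and $1$ elsewhere. We show that each $\alpha_i$, $i\in\sigma$, also vanishes near $a^*$.

Since $i$ is not freely priced, the other alternatives do not all lie in the hyperplane through $\sigma\setminus\{i\}$. Hence $w^k_i\ne0$ for some $k\notin\sigma$. If $d=1$, choose $k$ so that the other member of $\sigma$ lies between $x_i$ and $x_k$, which makes $w_i^k>0$. Write $w=w^k$, $S=\sigma\cup\{k\}$ and $a^0=a^*-e_k$.

The set $S\setminus\{i\}$ is a basis. Lemma 3 applies with $F=S\setminus\{i\}$ at points near $a^0$ that satisfy $(w\cdot a)/w_i>0$. Taking $G=F$ shows that $\alpha_i=0$ near those points. If $w_i>0$, they include $a^0+te_k$ for small $t>0$.

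If $w_i<0$, then $d\ge2$, and they include $a^0-te_k$ for small $t>0$. Put $F=S\setminus\{i,k\}$. Consider the budget that vanishes on $F$ and equals $-\delta$ at $i$. It equals $w_i\delta<0$ at $k$, and for small $\delta>0$ it is below $1$ off $S$. So Lemma 3 applies at $a^0$ itself.

The bundles are distinct, so $w$ has at least three nonzero entries. Choose $m\in F$ with $w_m\ne0$. Since $|F|=d\ge2$, we may use both $G=F$ and $G=F\setminus\{m\}$ in (5). Near $a^0$ this yields

$$(w\cdot a)\,\partial_k\alpha_i=0,\qquad (w\cdot a)\,\partial_m\partial_k\alpha_i=0.$$

Differentiating the first equation in $a_m$ and subtracting the second gives $w_m\partial_k\alpha_i=0$. Thus $\alpha_i$ does not depend on $a_k$ near $a^0$. Again it vanishes near $a^0+te_k$ for small $t>0$.

In both cases, the segment from $a^0+te_k$ to $a^*$ lies in $\Omega$. By (7), $\alpha_i$ vanishes near $a^*$. Hence all components of $\alpha$ vanish near $a^*$, contradicting Lemma 2. ∎

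### 2.2 Ordered Discrete Choice

**Three Quantities**: For $X=\{0,1,2\}$, write choice probabilities as functions of the unit price and income. Then (2) reads

$$\Pr[W(p,y,\eta)>c]=q_0(y-c,\ y)+q_2(c-y+2p,\ 2c-y+2p),\qquad c\ge y-p.\tag{8}$$

Both terms are demands at linear prices. For a consumer with convex preferences, $W$ is the numeraire which, together with one unit, yields the attained utility. Moving the reference quantity from zero to one thus removes the obstacle noted by Bhattacharya and Komarova.

**Four Quantities**: For $X=\{0,1,2,3\}$, a small example shows how badly identification fails. Let $h(u)$ equal $(u-70)/2$ truncated to $[-1,1]$. For $s,t\in\{-1,1\}$, consider the indifference path

$$a_0=u+30-2s,\qquad a_1=u,\qquad a_2=u-20-t\,h(u),\qquad a_3=a_2-10-2s.$$

The reservation prices for successive units are $30-2s$, $20+t\,h(y-p)$ and $10+2s$. Choice depends only on $t$ when $19\le p\le21$, and only on $s$ otherwise. The equal mixture of the two consumers with $st=1$ is therefore equivalent to the equal mixture of the two with $st=-1$.

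At $(p,y)=(40,100)$ everyone buys nothing and reaches $u=70+2s$. This is as good as three units with numeraire $40-st$. At $(5,55)$ everyone buys three units and keeps $40$. Everyone in the first population strictly prefers the second budget, and everyone in the second population strictly prefers the first.

### 2.3 Continuous Choice and Treatment Choice

We now take the textbook model, with $d\ge1$ divisible goods, a numeraire, and positive prices and incomes. Consumers are described by expenditure functions.

We use the following standard duality. Let $e(p,u)$ be concave and differentiable in $p$ on an open convex set. Let it be continuous and strictly increasing in $u$ with range $(0,\infty)$, and suppose $\nabla_pe>0$ and $e>p\cdot\nabla_pe$. Let $V(p,\cdot)$ be the inverse of $e(p,\cdot)$. Then $U(x,n)=\inf_pV(p,n+p\cdot x)$ has indirect utility $V$ and unique demand $\nabla_pe$. Indeed, a bundle affordable at $(p,e(p,u))$ attains $u$ exactly when its cost function $p'\mapsto n+p'\cdot x$ is the tangent plane of $e(\cdot,u)$ at $p$.

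Call such a consumer *regular* if $e$ is smooth on $(0,\infty)^d\times\mathbb R$, with $e_u>0$ and a negative definite Hessian in $p$.

**Theorem 2.** *Let a regular consumer $e$ be indifferent among distinct budgets $z_1,\dots,z_m$. There is a single demand distribution with the following property. For each strict ordering of the budgets, it is generated at all prices and incomes by two regular consumers, in equal proportions, who both rank the budgets in that order. Their expenditure functions can be chosen equal to $e$ outside a compact set, and arbitrarily close to $e$ in any $C^r$ norm.*

**Proof.** Write $z_i=(p_i,e(p_i,0))$, and choose disjoint closed balls of positive prices around the $p_i$. In ball $i$, take smooth cut-off functions $\chi_{i,0},\dots,\chi_{i,m+1}$ with values in $[0,1]$. Choose them so that each equals one on a neighborhood of the support of the next, and the last equals one at $p_i$.

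Let $T[t]$ and $D[t]$ be the flows on $\mathbb R$ of smooth, compactly supported vector fields that equal $1$ and $u$, respectively, on $[-1,1]$. Near the origin they are translations and dilations.

Fix a small $h>0$ and signs $\zeta_{ik}\in\{-1,1\}$, $k=1,\dots,m$. For $s\in\{-1,1\}$ and $p$ in ball $i$, define

$$\Phi^s(p,\cdot)=T[-sh\chi_{i,m+1}(p)]\circ D[s\zeta_{im}h\chi_{i,m}(p)]\circ\cdots\circ D[s\zeta_{i1}h\chi_{i,1}(p)]\circ T[sh\chi_{i,0}(p)].$$

Let $\Phi^s(p,\cdot)$ be the identity outside the balls, and put $e^s(p,u)=e(p,\Phi^s(p,u))$. Then $e^s=e$ outside a fixed compact set, and $e^s\to e$ smoothly as $h\to0$. So both consumers are regular for small $h$.

Fix a price $p$ in the support of some cut-off, and let $k$ be the last index whose support contains it. Near $p$, the later factors of $\Phi^s$ are the identity and the earlier factors do not depend on prices. The earlier factors thus merely relabel utility levels. Demand at $p$ is therefore determined by the sign in the $k$th factor alone. Whatever the $\zeta_{ik}$, one consumer has each sign. At all other prices both consumers have the demand of $e$. Hence the demand distribution does not depend on $\zeta$.

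Finally, let $N_i=\sum_k\zeta_{ik}$. Near $u=0$ we have $\Phi^s(p_i,u)=\exp(shN_i)(u+sh)-sh$. The utility of $z_i$ solves $\Phi^s(p_i,u)=0$, and so equals

$$sh\{\exp(-shN_i)-1\}.$$

This is strictly decreasing in $N_i$ for both values of $s$. Each $N_i$ can be given any of $m+1$ values, so every ordering arises. ∎

For $m=2$, the theorem applies to any two budget sets neither of which contains the other, since some Cobb–Douglas consumer is indifferent between them.

**Treatment Choice**: Suppose a planner must select one of these $m$ policies. She may experiment with prices and incomes, using a sample of any size in which each randomly drawn consumer is observed once. Her data have the same distribution in all the populations of Theorem 2, and so does tax revenue. Whatever rule she uses, there is a population in which she selects the unanimously best policy with probability at most $1/m$. There is also one in which she selects the unanimously worst with probability at least $1/m$.

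### 2.4 Identification at a Given Demand Distribution

The preceding results construct demand distributions at which identification fails. For two goods we can instead start from the observed one.

Let the price range over an open interval $P\subset(0,\infty)$, and income over $(0,\infty)$. Let $Q(\tau,p,y)$, $\tau\in[0,1]$, be the quantile function of demand. Call $Q$ *regular* if it is continuously differentiable and

$$0<Q<y/p,\qquad Q_\tau>0,\qquad \kappa\equiv-(Q_p+QQ_y)>0.$$

The last condition is the strict Slutsky inequality for quantile demand. Under it, each $Q(\tau,\cdot,\cdot)$ is the demand of a utility maximizer, whom we call the $\tau$-quantile consumer.

**Theorem 3.** *Let $Q$ be regular. Let $V(p,y)$ be continuously differentiable with $V_y>0$, and put $q^*=-V_p/V_y$. Suppose that $Q(0,\cdot,\cdot)\le q^*\le Q(1,\cdot,\cdot)$, and that*

$$2\,Q_\tau\,|Q-q^*|\,V_y\le\kappa\qquad\text{for all }\tau,p,y.\tag{9}$$

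*Then $Q$ is generated by a population of utility maximizers, with locally Lipschitz demands, all of whom strictly prefer $z$ to $z'$ whenever $V(z)\ge V(z')+1$.*

Condition (9) fixes the unit in which $V$ is measured. In money, this unit is of the order of the squared range of demand divided by the substitution effect. It does not grow with the size of the price change.

**Proof.** Let $R(t)$ be twice the distance from $t$ to the nearest integer. Let $\omega$ be uniform on $[0,1)$, and give consumer $\omega$ the demand

$$q_\omega(p,y)=Q\big(R(V(p,y)+\omega),\,p,\,y\big).$$

At each budget, $R(V+\omega)$ is uniform on $[0,1]$. Hence demand has quantile function $Q$.

Consider the solutions of $y'(p)=q_\omega(p,y(p))$. They are unique because $q_\omega$ is locally Lipschitz, and they exist on all of $P$ because $0<q_\omega<y/p$. Along a solution, $\theta(p)=V(p,y(p))+\omega$ satisfies

$$\theta'=V_y\,\{Q(R(\theta),p,y)-q^*\}.$$

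Since $R$ has Lipschitz constant $2$, condition (9) gives, almost everywhere,

$$y''\le-\kappa+2Q_\tau|\theta'|\le0.$$

The solutions are therefore concave. Indexed by their value at a fixed price, they form an expenditure function that generates $q_\omega$.

Because $q^*\ge Q(0,\cdot,\cdot)$, we have locally $\theta'\le\text{const}\cdot|\theta-k|$ for each integer $k$. By Gronwall's inequality, $\theta$ cannot cross an integer upwards as $p$ rises. Likewise, because $q^*\le Q(1,\cdot,\cdot)$, it cannot cross a point of $\mathbb Z+\frac12$ downwards. So the values of $V$ at any two budgets between which the consumer is indifferent differ by less than one. As $V_y>0$, the conclusion follows. ∎

**Corollary.** *Suppose that the closure of $P$ is a compact subset of $(0,\infty)$, and that $Q$ is regular on it. Let some quantile consumer $\tau_0\in(0,1)$ be indifferent between distinct budgets $z$ and $z'$. Then $Q$ is generated by two populations that are identical except for a group of positive mass. This group unanimously and strictly prefers $z$ in the first population, and $z'$ in the second. Hence the ASW difference between $z$ and $z'$ is not identified at $Q$ under any normalization with finite averages.*

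**Proof.** Write $z=(p_0,y_0)$, and assume without loss of generality that $z'$ has the higher price. Let $V^\tau(p,y)$ be the income that makes the $\tau$-quantile consumer as well off at price $p_0$ as she is at $(p,y)$. It is continuously differentiable in $(\tau,p,y)$, with $V^\tau_y>0$. Moreover, $V^\tau(z)=V^{\tau_0}(z')=y_0$, and $\partial_\tau V^\tau(z')<0$ because $Q_\tau>0$.

Keep the quantile consumers outside $[\tau_0-\delta,\tau_0+\delta]$. The remaining group has quantile function $t\mapsto Q(\tau_0-\delta+2\delta t,p,y)$. Let $M(p,y)=\max_\tau Q_\tau$. For this group, and $q^*=Q(\tau_0\pm\delta,\cdot,\cdot)$, the left side of (9) is at most $8\delta^2M^2V_y$.

Let $g_\tau(u)$ be the minimum of $(\min_{\tau'}\kappa)/(8M^2V^\tau_y)$ over the compact curve $\{V^\tau=u\}$. It is positive and continuous in $(\tau,u)$. For $\tau=\tau_0\pm\delta$, the function

$$V=\delta^{-2}\int_{y_0}^{V^\tau}g_\tau(u)\,du$$

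therefore satisfies (9) for the group. We have $V(z)=0$, while $\mp V(z')\ge c/\delta$ for some $c>0$ and all small $\delta$. Apply Theorem 3 to the group, once with each sign. ∎

## 3 Illustration: Cobb–Douglas Demand

Suppose that at every price and income the budget share $\beta$ of a good is uniform on $[0.48,0.52]$. These data are fitted exactly by Cobb–Douglas consumers with nearly identical tastes. Here $Q=\beta y/p$, $Q_\tau=0.04\,y/p$, and $\kappa=\beta(1-\beta)y/p^2\ge0.2496\,y/p^2$. For any $\beta^*\in[0.48,0.52]$, the function

$$V=\frac{\log y-\beta^*\log p}{0.013}$$

satisfies (9) at all budgets, because $2(0.04)^2/0.013<0.2496$.

Consider a reform that doubles the price and multiplies income by $\sqrt2$. Half of the Cobb–Douglas consumers gain and half lose. The reform changes $V$ by $(0.5-\beta^*)\log2/0.013$. This exceeds $1$ for $\beta^*=0.48$ and is below $-1$ for $\beta^*=0.52$. By Theorem 3, the same data are generated by a population in which everyone gains, and by one in which everyone loses.

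More generally, multiply the price by $\exp(t)$, $t>0$, and consider the average change in log income that compensates consumers. In any population with continuous demands that fits the data, almost every consumer's share stays in $[0.48,0.52]$ at all budgets. The average thus lies in $[0.48t,\ 0.52t]$. By Theorem 3 and mixing, the identified set contains

$$[\,0.48t+0.013,\ \ 0.52t-0.013\,].$$

For large price changes, knowing the distribution of demand therefore adds almost nothing to knowing its support.

The consumers in this example have large income effects of both signs. Restricting income effects, as in Hausman and Newey 2016, can therefore narrow the identified set considerably. Theorems 1 and 2 show that strict bounds on income effects, however tight, do not restore point identification in general.

## 4 Conclusion

Under unrestricted heterogeneity, demand identifies average social welfare, for some choice of interpersonal comparisons, only if an alternative is freely priced or there are three ordered quantities. Elsewhere the difficulty cannot be removed by changing the welfare measure, and with divisible goods it extends to the Pareto ranking. Point identification in those settings requires nonlinear prices, repeated observations of the same consumers, or substantive restrictions on preferences.

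Two questions remain open here. Theorem 3 gives the identified set only up to its stated tolerance, and its corollary has been proved only for two goods.

## 5 Technical Appendix

### 5.1 Proof of Lemma 2

**The measures**: The vectors $r^k=\mathbf 1+(\varepsilon/2)e_k$ lie in $K$ and are linearly independent. Use coordinates $a=\sum_ks_kr^k$, with volume scaled so that $ds=da$, and write $D_k=\partial/\partial s_k$.

Each line $\Gamma$ parallel to $r^k$ is an admissible path. It carries the nonatomic measure $dv_\Gamma$, which is positive on intervals. Integrate these measures over the lines with respect to $ds_{-k}$, and call the result $\beta_k$. For $a\in\Gamma$ we have $v_\Gamma(a)=W((\min_ja_j)\mathbf 1,\Gamma)$, which is measurable and locally bounded. So $\beta_k$ is a Radon measure, and it is positive on every nonempty open set.

Define $\alpha$ by the equations $\sum_jr^k_j\alpha_j=\beta_k$. Its components cannot all vanish on a nonempty open set. If $Z=\sum_kZ^kr^k$, then $Z\cdot\alpha=\sum_kZ^k\beta_k$.

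**The populations**: Write $e_i=\sum_kc_{ik}r^k$. Then

$$Z=\sum_{k\ne m}c_{ik}c_{jm}\{(D_m\varphi)r^k-(D_k\varphi)r^m\}.$$

Fix $k\ne m$, and consider rectangles $[s_k,s'_k]\times[s_m,s'_m]$, with the remaining coordinates $\bar s$ fixed. Associate two paths with each rectangle. Both run parallel to $\mathbf 1$ below its lower corner and above its upper corner. In between, $\Gamma^+$ moves first along $r^k$ and then along $r^m$, while $\Gamma^-$ moves in the opposite order.

Let $\rho$ be a continuous probability density on $\mathbb R$, with compact support to the left of all $s$-coordinates of points of $C$. Give the rectangles the signed density

$$g=\rho(s_k)\,\rho(s_m)\,D_kD_m\varphi(s'_k,s'_m,\bar s).$$

The rectangles whose top edge passes through a given point have total density $-D_m\varphi$ there, as one sees by integrating over $s_k,s_m,s'_k$. Those whose bottom edge passes through it have total density zero, as one sees by integrating over $s'_m$. Thus the signed measure $\int g\,(\delta_{\Gamma^+}-\delta_{\Gamma^-})$ places net density $D_m\varphi$ on edges parallel to $r^k$. In the same way it places net density $-D_k\varphi$ on edges parallel to $r^m$. The tails cancel.

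Sum over $k\ne m$ with weights $c_{ik}c_{jm}$. The resulting signed measure places net density $Z^k$ on edges parallel to $r^k$. It has total mass zero, so it equals $(\mu-\mu')/\gamma$ for some $\gamma>0$. Here $\mu$ uses $\Gamma^+$ where the weight is positive and $\Gamma^-$ where it is negative, and $\mu'$ does the reverse. Both populations have compact support.

**Choice probabilities**: Given the shape of the rectangle, its lower corner has a density on $\mathbb R^{\mathcal J}$. A tie at $\ell$ requires the path to meet a given affine subspace of codimension two, which therefore has probability zero. It follows that each $q_h$ is continuous on $\mathbb R^{\mathcal J}$.

For any path and any continuous $f$ with compact support,

$$\int f(t)\,1\{h\text{ is optimal at }(t,\ell_{-h})\}\,dt=\int_\Gamma f(a_h)\,1\{a_{-h}\ge\ell_{-h}\}\,da_h.$$

Integrate this against $\mu-\mu'$. Since $da_h=r^k_h\,ds_k$ on edges parallel to $r^k$, the right side becomes $\gamma\int f(a_h)1\{a_{-h}\ge\ell_{-h}\}Z_h\,da$. Both sides of (3) are continuous in $\ell_h$, so (3) follows.

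**Welfare**: For any path,

$$W(\ell',\Gamma)-W(\ell,\Gamma)=\int_\Gamma\big(1\{a\ge\ell\}-1\{a\ge\ell'\}\big)\,dv_\Gamma.$$

The rectangles, and the points $b(\ell,\Gamma^\pm)$ for $\ell\in B_0$, lie in a cube that depends only on the menu and $\varepsilon$. Apply Lemma 1 to that cube. On each straight piece of $\Gamma^\pm$ inside it, $dv_{\Gamma^\pm}$ coincides with the measure carried by the line containing that piece. Integrating the last display against $\mu-\mu'$ therefore gives

$$\gamma\int\big(1\{a\ge\ell\}-1\{a\ge\ell'\}\big)\sum_kZ^k\,d\beta_k,\qquad \ell,\ell'\in B_0.$$

This is (4). ∎

### 5.2 Infinite Menus

Let $X$ be infinite, with no freely priced alternative, and suppose (c) holds. Take a basis in $X$. For each of its points, add a different point of $X$ lying off the hyperplane through the rest of the basis. If $d=1$, add further points until there are at least four. This gives a finite menu $\{x_j:j\in\mathcal J\}$ for which (a) fails. Choose $\sigma$ and the ball $B$ for this menu as in Section 2.1.

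**Extending preferences**: Take constants $M'\ge M$. Put $M_j=M'$ for $j\in\sigma$, and $M_j=M$ otherwise. Extend a consumer on the finite menu to $X$ by

$$U(x,n)=\max_jU_j(n-M_j|x-x_j|).$$

The numeraire needed to reach utility $u$ at $x$ is $\min_j\{U_j^{-1}(u)+M_j|x-x_j|\}$. Its increments lie between the smallest and largest increments of the $U_j^{-1}$. So extension preserves the bound on income effects. It is also continuous.

Define

$$\tilde\ell_j(z)=\max_{x\in X}\{y-p\cdot x-M_j|x-x_j|\}.$$

The extended consumer attains $\max_jU_j(\tilde\ell_j(z))$. Her optimal set is the union of the maximizers in this display, over the indices $j$ that are optimal at $\tilde\ell(z)$. If $|p|<M$, then $\tilde\ell_j(z)=y-p\cdot x_j$.

For large $M$, the normalization on $X$ thus induces one on the finite menu. The induced normalization satisfies (c) for any two populations whose choice distributions agree at all the vectors $\tilde\ell(z)$. It remains to check that the pairs used in Section 2.1 have this property.

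**Checking equivalence**: Adding a common consumer in Step 1 preserves the property. The pairs in Step 2 agree on all of $\mathbb R^{\mathcal J}$. By (6), the pairs in Step 4 can differ only at vectors outside $L$ that satisfy $|\ell_j|<2$ for $j\in\sigma$ and $\ell_j<2$ for all $j$. We show that any $\tilde\ell(z)$ satisfying these bounds belongs to $L$.

Choose $M$ so large that $|y-p\cdot x_j|\le2$ for all $j\in\sigma$ implies $|p|<M$. The bound on $\tilde\ell_k(z)$ for one $k\notin\sigma$ gives

$$y-p\cdot x\le A\equiv2+M\operatorname{diam}X\qquad\text{for all }x\in X.$$

For $j\in\sigma$, let $x'_j$ attain $\tilde\ell_j(z)$. Then $-2\le y-p\cdot x'_j\le A$, and $M'|x'_j-x_j|\le A+2$. For large $M'$, the points $x'_j$ are therefore uniformly close to the basis $\sigma$. Hence $|p|\le A'$, where $A'$ does not depend on $M'$.

Take $M'>A'$. Then $x'_j=x_j$, so $|y-p\cdot x_j|<2$ for $j\in\sigma$. Thus $|p|<M$ and $\tilde\ell(z)\in L$. The contradiction of Section 2.1 now applies, which completes the proof of Theorem 1. ∎
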